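\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\epsilon}
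\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Growth of Arithmetic Orbits]{Growth of Arithmetic Orbits and Integral Points on Homogeneous Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for any arithmetic group, any rational representation and any rational vector, the number of points of the orbit in a ball of radius $T$ is $T^{a+o(1)}$ for a rational number $a$, which is the growth exponent of a truncated volume. In particular, the integral points of every affine homogeneous variety of a reductive group have a rational growth exponent. We also show that the finer formula $cT^a(\log T)^b$ can fail for a closed orbit of a semisimple group, and that the $o(1)$ cannot be improved in general without improving Roth's theorem.
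\end{abstract}
\maketitle

\section{Introduction}\label{intro}
The subject of this paper is the rate of growth of orbits of arithmetic groups. Many classical counting problems are of this kind: one may count the forms equivalent to a given integral form, the integral matrices conjugate to a given one, or the integral points on a quadric. In each case an arithmetic subgroup $\Ga$ of a linear algebraic $\bQ$-group $\bG$ acts on a rational vector $v$, and one studies
$$N(T)=\#\{x\in\Ga v:\|x\|\leq T\}.$$
Duke, Rudnick and Sarnak \cite{DRS93} posed the problem of finding the asymptotic behaviour of the number of integral points on an affine homogeneous variety, which is a finite sum of such functions. The problem has been solved under various hypotheses on the stabilizer of $v$, for example in the following cases.
\begin{itemize}
\item Symmetric varieties whose stabilizer has finite covolume (see \cite{DRS93,EM93,GOS09}).
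\item Reductive stabilizers lying in no proper parabolic $\bQ$-subgroup, provided that the balls do not focus (see \cite{EMS96}).
\item A semisimple group inside the space of matrices of a representation (see \cite{Mau07,GW07}).
\item Horospherical stabilizers (see \cite{MSG14}).
\item Maximal tori of infinite covolume (see \cite{OS14,SZ19,Zha19}).
\end{itemize}
The most general results that we know of are due to Zhang \cite{Zha21,Zha24}. They cover large reductive stabilizers, and also semisimple simply connected groups and stabilizers without compact factors if the height is suitably chosen.

In these works one compares $N(T)$ with a volume, or a weighted volume, by proving that translates of an orbit of the stabilizer equidistribute. The resulting formulas have the shape $cT^a(\log T)^b$, which is also the shape of the volumes \cite{CLT10}. For a general vector the translates need not equidistribute, and most of the volume may lie far out in the cusps, where there are no lattice points. To our knowledge, both of the following forms of the problem have remained open.

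\begin{question}\label{q}
Let $\bG$, $\Ga$ and $v$ be as above.
\begin{enumerate}
\item Does $\log N(T)/\log T$ always converge? If so, what is the limit, and is it rational?
\item If $\bG$ is semisimple and $\bG v$ is closed, is $N(T)$ always asymptotic to $cT^a(\log T)^b$ for some $c>0$ and $a,b\in\bR$?
\end{enumerate}
\end{question}

We answer both parts. The limit in (1) always exists, is rational, and is the value of a finite family of linear programs. The answer to (2) is no.

Our starting point is an idea of Shapira and Zheng \cite{SZ19}. To study a translate of a divergent diagonal orbit, they discard the part on which one of finitely many rational eigenvectors is short. What remains is a convex polytope. They show that most of this polytope stays in a compact set, and that its volume is the correct normalization. We apply the same truncation to the whole ball in an arbitrary homogeneous space. After a resolution of singularities, the truncated ball is described in logarithmic coordinates by finitely many convex polyhedra, and the exponent can be read off from them.

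\section{Basic definitions and results}\label{defres}
\subsection{Truncated volumes}
Linear algebraic groups over $\bQ$ are written in boldface, and their groups of real points by the corresponding plain letters. Representations are finite dimensional and defined over $\bQ$, and each is equipped with an arbitrary norm on its real points. A subgroup of $\bG(\bQ)$ is arithmetic if it is commensurable with $\bG(\bZ)$. We write $f\ll g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$.

For a group $\bG$ with identity component $\bG^0$, let $\bG^1$ be the identity component of the common kernel of the $\bQ$-characters of $\bG^0$. The group $\bG^1$ has no nontrivial $\bQ$-character, and $G^1$ is unimodular. If $\Ga$ is arithmetic, then $\Ga\cap G^1$ has finite index in $\Ga$ and is a lattice in $G^1$ \cite{BHC62}. Passing to a subgroup of finite index changes $N(T)$ only by bounded factors in the value and in the argument. So nothing is lost by assuming $\bG=\bG^1$.

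Under this assumption, let $\bL$ be the stabilizer of $v$ in $\bG$, and put
$$\bH=\bL^1,\qquad \Ga_H=\Ga\cap H,\qquad n=\dim\bG/\bH.$$
We fix compatible invariant measures $m_G$, $m_H$ and $m_{G/H}$. A \emph{test vector} is a nonzero rational vector, in any representation of $\bG$, which is fixed by $\bH$.

\begin{definition}\label{defvol}
For a finite set $\cW$ of test vectors and $\delta>0$, the \emph{truncated volume} is
$$\cV_{\cW,\delta}(T)=m_{G/H}\left(\{gH:\ \|gv\|\leq T,\ \|gw\|\geq\delta\text{ for all }w\in\cW\}\right).$$
\end{definition}

For small $\delta$ the truncation removes no point of $\Ga H/H$, because $\Ga w$ consists of nonzero vectors of a lattice.

\subsection{Main results}
The following theorem answers the first part of Question \ref{q}. No hypothesis is made on the group, the stabilizer or the orbit.

\begin{theorem}\label{thA}
Let $\bG$ be a linear algebraic $\bQ$-group, $\Ga$ an arithmetic subgroup, and $v$ a rational vector in a representation of $\bG$. There is a rational number $a\geq0$ such that for every $\eps>0$ and all large $T$
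$$T^{a-\eps}\ll N(T)\ll T^a(\log T)^{\dim\bG}.$$
In particular $\log N(T)/\log T\to a$.
\end{theorem}

We will obtain Theorem \ref{thA} from the next statement, which identifies $a$.

\begin{theorem}\label{thB}
Suppose that $\bG=\bG^1$. There are a finite set $\cW$ of test vectors and a rational number $a\ge0$ such that for all sufficiently small $\delta>0$, every $\eps>0$ and all large $T$
$$T^{a-\eps}\ll N(T)\ll\cV_{\cW,\delta}(2T)\ll T^a(\log T)^n.$$
\end{theorem}

\begin{remark}
The middle inequality holds for every finite set of test vectors (Lemma \ref{upper}). Hence $a$ is the smallest growth exponent of any truncated volume. At the level of exponents, therefore, the volume heuristic needs only one correction, namely that nonzero integral vectors are not short. The number $a$ is given explicitly in Definition \ref{defa}. We make no attempt to optimize the power of $\log T$, and the constant in the lower bound is ineffective.
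\end{remark}

Here are three examples.
\begin{enumerate}
\item[(1)] Let $\SL(d)$ act by conjugation on a diagonal matrix $v$ with distinct integral eigenvalues. Then $\bL$ is the diagonal torus and $\bH$ is trivial. Take for $\cW$ the wedge products $e_I$ of standard basis vectors. The set of traceless diagonal matrices $\mathbf t$ for which $g\exp(\mathbf t)$ survives the truncation is the polytope $\Omega_{g,\delta}$ of \cite{SZ19}. Up to a constant, $\cV_{\cW,\delta}(T)$ is the integral of $\Vol(\Omega_{g,\delta})$ over a ball in $G/L$. Here the truncation accounts for a power of $\log T$.
\item[(2)] Let $\bG=\SL(2)$ and $v=(I,e_1^{\otimes3}\otimes e_2^{\otimes2})$, where $\bG$ acts on the matrix $I$ by left multiplication. The orbit is closed and the stabilizer is trivial. If the columns of $g$ have lengths $s_1,s_2$, then $\|gv\|\asymp\max(s_1,s_2,s_1^3s_2^2)$, and a dyadic range of $(s_1,s_2)$ with $s_1s_2$ large has Haar measure $\asymp s_1s_2$. So the full ball has volume $\asymp T^{2/3}$. With $\cW=\{e_1,e_2\}$ the truncated volume is $\asymp T^{1/2}$, and the matrices fixing $e_1$ show that $N(T)\asymp T^{1/2}$. Here the truncation changes the exponent.
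\item[(3)] Theorem \ref{thA} applies to the $\GL(d,\bZ)$-equivalence class of any integral form or tensor, however singular, and to the simultaneous conjugacy class of any tuple of integral matrices. By restriction of scalars it also applies over rings of integers of number fields.
\end{enumerate}

\subsection{Applications}
Let $\mathbf X$ be a closed orbit of a reductive $\bQ$-group, defined over $\bQ$, in a representation with a fixed lattice. By \cite[Theorem 6.9]{BHC62}, the set $\mathbf X(\bZ)$ of lattice points on $\mathbf X$ is a finite union of orbits of an arithmetic group. Write $N_{\mathbf X}(T)$ for the number of these points of norm at most $T$. Theorem \ref{thA} gives the following.

\begin{corollary}\label{corX}
If $\mathbf X(\bZ)\neq\emptyset$, then $N_{\mathbf X}(T)=T^{a+o(1)}$ for a rational number $a\ge0$.
\end{corollary}

Our last theorem answers the second part of Question \ref{q}. For an irrational real number $\xi$, let $p_j/q_j$ be the convergents of its continued fraction. For $R\geq1$ let $q(R)$ be the largest $q_j$ not exceeding $R$.

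\begin{theorem}\label{thC}
Let $\xi$ be an irrational totally real algebraic integer. There are a closed orbit $\mathbf X$ of a semisimple simply connected $\bQ$-group, whose integral points form a single arithmetic orbit, a Euclidean norm, and a constant $c_0>0$, such that for large $T$
$$T^3q(c_0T)\ll N_{\mathbf X}(T)\ll T^3q(2T).$$
Moreover:
\begin{enumerate}
\item There are no $c>0$ and $a,b\in\bR$ with $N_{\mathbf X}(T)\sim cT^a(\log T)^b$.
\item The convergence of $\log N_{\mathbf X}(T)/\log T$ is equivalent to $q_{j+1}=q_j^{1+o(1)}$, which is Roth's theorem for $\xi$. The limit is $4$.
\item For $b\geq0$, the bound $N_{\mathbf X}(T)\gg T^4(\log T)^{-b}$ is equivalent to $q_{j+1}\ll q_j(\log q_j)^b$.
\end{enumerate}
\end{theorem}

Thus Corollary \ref{corX} contains Roth's theorem for totally real numbers. Replacing $T^{-\eps}$ in Theorem \ref{thA} by a power of $\log T$ would give the bound in (3), which as far as we know has not been proved for any algebraic number of degree at least three.

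Besides \cite{SZ19}, we draw on the following earlier ideas. Volumes of balls were computed by resolution of singularities in \cite{CLT10}. That regular functions restrict the directions in which integral points can go to infinity appears in \cite{Wil24}, and a related failure of the volume heuristic for rational points is discussed in \cite{TBT16}. Our lower bound combines the nondivergence theorem of Kleinbock and Margulis \cite{KM98} with Schmidt's subspace theorem. This combination is due to Breuillard and de Saxc\'e \cite{BdS24}, and the use of filtrations in it goes back to Faltings and W\"ustholz \cite{FW94}.

The remaining sections are arranged as follows.
\begin{itemize}
\item Section \ref{aux} contains three lemmas on arithmetic groups, including the bound of $N(T)$ by truncated volumes.
\item In section \ref{charts} we cover $G/H$ by monomial charts with algebraic coefficients. In section \ref{con} we attach convex polyhedra to them, define $a$, and bound the truncated volume.
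\item Section \ref{nondiv} shows that a point of one of the polyhedra gives a subset of $G$ of which a definite proportion stays nearly bounded in $G/\Ga$.
\item Theorems \ref{thA} and \ref{thB} are proved in section \ref{proof}, and Theorem \ref{thC} in section \ref{app}.
\end{itemize}

\section{Auxiliary results on arithmetic groups}\label{aux}
From here until section \ref{proof} we assume $\bG=\bG^1$. If $n=0$, the orbit is a point and there is nothing to prove, so we also assume $n\geq1$. Since $\Ga_H$ has finite index in $\Ga\cap L$, we have
\begin{equation}\label{cosets}
N(T)\asymp\#\{\gamma\in\Ga/\Ga_H:\|\gamma v\|\leq T\}.
\end{equation}

\begin{lemma}\label{upper}
For every finite set $\cW$ of test vectors and all sufficiently small $\delta>0$, we have $N(T)\ll\cV_{\cW,\delta}(2T)$.
\end{lemma}
\begin{proof}
Choose a compact neighborhood $B_0$ of $1$ in $G$ with $B_0^{-1}B_0\cap\Ga=\{1\}$, whose elements change norms by a factor of at most $2$ in the finitely many representations involved. Let $\delta$ be so small that $\|\gamma w\|\geq2\delta$ for all $\gamma\in\Ga$ and $w\in\cW$. The subsets $B_0\gamma\Ga_H/\Ga_H$ of $G/\Ga_H$, for $\gamma$ as in \eqref{cosets}, are disjoint and have measure $m_G(B_0)$. They lie over the subset of $G/H$ which defines $\cV_{\cW,\delta}(2T)$. Every fiber of $G/\Ga_H\to G/H$ has the finite measure $m_H(H/\Ga_H)$, and the lemma follows.
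\end{proof}

The ball $\{gH:\|gv\|\le T\}$ need not be compact. The next lemma shows that it becomes compact after truncation.

\begin{lemma}\label{proper}
There is a finite set $\cW_0$ of test vectors such that for any $C,\delta>0$ the set
$$\{gH:\ \|gv\|\leq C,\ \|gw\|\geq\delta\text{ for all }w\in\cW_0\}$$
is relatively compact in $G/H$.
\end{lemma}
\begin{proof}
Let $\partial$ be the complement of $\bG v$ in its Zariski closure. Let $\mathcal I$ be the space of polynomials of degree at most $d$ which vanish on $\partial$, with $d$ so large that $\partial$ is their common zero set. This is a representation of $\bG$. Evaluation at $v$ is a test vector $w_0\in\mathcal I^*$, and $gw_0$ is evaluation at $gv$.

The variety $\bG/\bL^0$ is finite over the quasi-affine variety $\bG v$, so it is quasi-affine, and every line bundle on it has a nonzero section. Hence for each $\bQ$-character $\chi$ of $\bL^0$ there is a nonzero $f\in\bQ[\bG]$ with $f(gl)=\chi(l)f(g)$. Under right translation $f$ generates a finite dimensional representation, in which it is a test vector with character $\chi$. Let $\chi_1,\dots,\chi_s$ be a basis of the group of $\bQ$-characters of $\bL^0$. Let $\cW_0$ consist of $w_0$ and one such vector for each of the characters $\chi_i^{\pm1}$.

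If $\|gv\|\leq C$ and $\|gw_0\|\geq\delta$, then $gv$ lies in a compact subset of $(\bG v)(\bR)$. The orbit $Gv$ is open and closed in $(\bG v)(\bR)$ and homeomorphic to $G/L$. Therefore $g=bl$, with $b$ in a compact set and $l\in\bL^0(\bR)$. The remaining inequalities give $|\chi_i(l)|\asymp1$ for all $i$, which confines $l$ to a compact set modulo $H$.
\end{proof}

We will also need a quantitative form of Mahler's criterion.

\begin{lemma}\label{reduction}
There are a representation $V_0$ with a $\Ga$-stable lattice $\bZ^k\subset V_0(\bQ)$, and a compact symmetric neighborhood $B$ of $1$ in $G$, with the following property. If $R\geq1$ and every nonzero vector of $g\bZ^k$ has norm at least $e^{-R}$, then $g\in B^{\lceil R\rceil}\Ga$.
\end{lemma}
\begin{proof}
Write $\bG=\mathbf M\ltimes\mathbf U$, with $\mathbf M$ reductive and $\mathbf U$ unipotent. Let $V_0$ be a nonzero self-dual representation which is trivial on $\mathbf U$ and faithful on $\mathbf M$. Let $A$ be the identity component of the real points of a maximal $\bQ$-split torus of $\mathbf M$. By reduction theory \cite[\S12 and \S15]{Bor69}, there are a compact set $C_M\subset M$ and a finite set $\Xi\subset\mathbf M(\bQ)$ with $M=C_MA\,\Xi\,(\Ga\cap M)$. Also $U=C_U(\Ga\cap U)$ for a compact set $C_U$. Since $M$ normalizes $U$, every $g\in G$ can be written
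$$g=b\,t\,\zeta\,u\,\gamma,\qquad b\in C_M,\ t\in A,\ \zeta\in\Xi,\ u\in C_U,\ \gamma\in\Ga.$$
For each weight $\chi$ of $A$ in $V_0$, fix a nonzero weight vector $e_\chi$ with $\Xi^{-1}e_\chi\subset\bZ^k$. The lattice $g\bZ^k$ contains $g\gamma^{-1}\zeta^{-1}e_\chi=\chi(t)be_\chi$, so $\chi(t)\gg e^{-R}$. By self-duality $|\log\chi(t)|\leq R+O(1)$ for all weights. As $V_0$ is faithful on $A$, the element $t$ is a product of $O(R)$ elements of a fixed compact set. It remains to take $B$ large enough.
\end{proof}

The set $B^2$ is covered by finitely many left translates of $B$. Hence there is $C>1$ such that for all $j\geq1$
\begin{equation}\label{powers}
m_G(B^j)\leq C^j,\qquad\|bx\|\leq C^j\|x\|\quad(b\in B^j),
\end{equation}
where $x$ is any vector of the representation containing $v$.

\section{Monomial charts}\label{charts}
In this section we introduce the coordinates in which all later computations take place. Let $\bK$ be the field of real algebraic numbers, and write $\one=(1,\dots,1)$. Let $\cR_n$ be the ring of series $z^{-M\one}f(z)$ in $z=(z_1,\dots,z_n)$. Here $M\in\mathbb N$, and $f$ is a power series with coefficients in $\bK$ which converges near the closed unit polydisc of $\bC^n$.

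\begin{definition}
Let $f=\sum_mf_mz^m$ be a nonzero vector with entries in $\cR_n$. For $\tau\in\bR^n_{\geq0}$, its \emph{degree} is
$$\deg_\tau f=\max\{-\ip m\tau:f_m\neq0\}.$$
We put $\deg_\tau0=-\infty$.
\end{definition}

A subset of $\bZ^n$ which is bounded below has finitely many minimal elements for the coordinatewise order (Dickson's lemma). So $\tau\mapsto\deg_\tau f$ is the maximum of finitely many integral linear forms. Writing $e^{-\tau}=(e^{-\tau_1},\dots,e^{-\tau_n})$, we have
\begin{equation}\label{degbound}
\|f(e^{-\tau})\|\ll_f\exp(\deg_\tau f).
\end{equation}
Clearly $\deg_\tau(f+f')\le\max(\deg_\tau f,\deg_\tau f')$ and $\deg_\tau(f\wedge f')\leq\deg_\tau f+\deg_\tau f'$.

\begin{lemma}\label{finite}
As $f$ ranges over the nonzero elements of a finite dimensional $\bQ$-vector space of such vectors, only finitely many functions $\tau\mapsto\deg_\tau f$ occur.
\end{lemma}
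\begin{proof}
Consider the finitely many minimal elements of the union of the supports of all $f$. The vectors $f$ with $f_m\neq0$ for each of these $m$ have the same degree function. The other vectors lie in finitely many proper subspaces, and we conclude by induction on the dimension.
\end{proof}

\begin{proposition}\label{chart}
There is a finite family of analytic maps $\varphi:(0,1)^n\to G$ with the following properties, where $\bar\varphi(z)=\varphi(z)H$.
\begin{enumerate}
\item In every representation of $\bG$, the entries of $\varphi(z)$ and $\varphi(z)^{-1}$ belong to $\cR_n$.
\item Each $\bar\varphi$ is a local diffeomorphism whose fibers have bounded cardinality. The images cover $G/H$ up to a null set.
\item There is $\alpha_\varphi\in\bZ^n$ such that in the coordinates $z=e^{-\tau}$ the pullback of $m_{G/H}$ by $\bar\varphi$ is $\asymp e^{\ip{\alpha_\varphi}\tau}d\tau$.
\item For $w\in\{v\}\cup\cW_0$, the function $\tau\mapsto\deg_\tau(\varphi w)$ is linear, and $\|\varphi(e^{-\tau})w\|\asymp\exp(\deg_\tau(\varphi w))$.
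\end{enumerate}
\end{proposition}
\begin{proof}
Let $\pi:\bG\to\bG/\bH$ be the projection. The measure $m_{G/H}$ is, up to a constant, given by an invariant algebraic volume form $\omega$ on $\bG/\bH$, which exists because $\bH$ has no nontrivial $\bQ$-character. By semialgebraic choice \cite[Chapter 6, \S1]{vdD98}, the map $G\to\pi(G)=G/H$ has a semialgebraic section defined over $\bK$. The Zariski closure of the image of this section is a $\bK$-variety of dimension $n$. Discard from it a closed subset whose image under $\pi$ has dimension less than $n$. We obtain finitely many smooth $\bK$-subvarieties $Y\subset\bG$ on which $\pi$ is \'etale, such that the sets $\pi(Y(\bR))$ cover $G/H$ up to a null set.

Fix one such $Y$, and let $\sigma:Y\to\bG$ be the inclusion. By Hironaka's theorem \cite{Hir64}, there is a smooth projective $\bK$-variety $Z$ containing $Y$ as the complement of a divisor $D$ with strict normal crossings. After further blowups over $D$, we may assume that for each $w\in\{v\}\cup\cW_0$ the fractional ideal generated by the coordinates of $\sigma w$ is invertible. These ideals are trivial on $Y$, and $\pi^*\omega$ has no zero or pole on $Y$.

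Let $P\in Z(\bR)$. On a Zariski neighborhood of $P$ there are \'etale coordinates $z_1,\dots,z_n$, defined over $\bK$, in which $D$ is given by $z_1\cdots z_j=0$ and $z_1(P)=\dots=z_j(P)=0$. On a small complex neighborhood of $P$ they are holomorphic coordinates, and we have the following.
\begin{itemize}
\item Every regular function on $Y$ is a Laurent monomial in $z_1,\dots,z_j$ times a holomorphic function.
\item The form $\pi^*\omega$ is such a monomial times a nowhere vanishing holomorphic form.
\item Each $\sigma w$, for $w\in\{v\}\cup\cW_0$, is such a monomial times a nowhere vanishing holomorphic vector.
\end{itemize}
Translate $z_{j+1},\dots,z_n$ by elements of $\bK$ so that the origin becomes a point very close to $P$. This point is real and algebraic, so Taylor expansions at it have coefficients in $\bK$. After rescaling by a rational number, the closed unit polydisc lies in our complex neighborhood and contains $P$ in its interior.

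Since $Z(\bR)$ is compact, it is covered by finitely many of the resulting cubes $(-1,1)^n$. Divide each cube into its $2^n$ open orthants, change signs to identify them with $(0,1)^n$, and let $\varphi$ be the restriction of $\sigma$. The three properties above give (1), (3) and (4). Property (2) holds because an \'etale morphism of varieties has fibers of bounded cardinality.
\end{proof}

We fix such a family and call its members \emph{charts}.

\section{Convex polyhedra}\label{con}
We now choose the set $\cW$, define the exponent $a$, and estimate the truncated volume. With $V_0$ as in Lemma \ref{reduction}, consider the full exterior algebras
$$W_1=\textstyle\bigwedge V_0,\qquad W_2=\bigwedge W_1,\qquad W_3=\bigwedge W_2.$$
Apply Lemma \ref{finite} to the series $\varphi w$, where $w$ runs over the rational $\bH$-fixed vectors of $W_3$. We get a finite set $\cW_1$ of test vectors in $W_3$ with the following property. For every chart $\varphi$ and every test vector $w\in W_3$, the degree function of $\varphi w$ equals that of $\varphi w'$ for some $w'\in\cW_1$. Put
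$$\cW=\cW_0\cup\cW_1.$$

\begin{definition}\label{defa}
For a chart $\varphi$, let
$$\Omega_\varphi=\{\tau\in\bR^n_{\geq0}:\ \deg_\tau(\varphi v)\leq1,\ \deg_\tau(\varphi w)\geq0\text{ for all }w\in\cW\}.$$
We define
$$a=\max_\varphi\ \sup_{\tau\in\Omega_\varphi}\ip{\alpha_\varphi}\tau.$$
\end{definition}

Since $0\in\Omega_\varphi$, we have $a\geq0$. For each $w\in\cW$, write $\deg_\tau(\varphi w)$ as a maximum of finitely many integral linear forms, using a single form if $w\in\cW_0$. Choose one of these forms $\ell_w$ for every $w$, and for $R\geq0$ put
$$Q_R=\{\tau\in\bR^n_{\geq0}:\ \deg_\tau(\varphi v)\leq R,\ \ell_w(\tau)\geq0\text{ for all }w\in\cW\}.$$
Then $Q_1$ is a rational convex polyhedron with recession cone $Q_0$, and $Q_R=RQ_1$ for $R>0$. The set $\Omega_\varphi$ is the union of the polyhedra $Q_1$ over the finitely many choices of the $\ell_w$.

\begin{lemma}\label{recession}
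For every such choice, $\ip{\alpha_\varphi}\tau<0$ for all nonzero $\tau\in Q_0$.
\end{lemma}
\begin{proof}
Suppose that $0\ne\tau_0\in Q_0$ and $\ip{\alpha_\varphi}{\tau_0}\geq0$. Consider the tube $\mathcal T=\bR_{\geq0}\tau_0+(0,1)^n$. By Proposition \ref{chart}(4), for $\tau\in\mathcal T$ we have $\|\varphi(e^{-\tau})v\|\ll1$ and $\|\varphi(e^{-\tau})w\|\gg1$ for all $w\in\cW_0$. By Lemma \ref{proper}, the image of $\mathcal T$ in $G/H$ has finite measure. Proposition \ref{chart}(2),(3) then gives $\int_{\mathcal T}e^{\ip{\alpha_\varphi}\tau}d\tau<\infty$. This is impossible, because $\mathcal T$ has infinite Lebesgue measure and the integrand is bounded below on it.
\end{proof}

\begin{proposition}\label{volume}
The number $a$ is finite and rational, and the supremum defining it is attained. For every $\delta>0$ and $T\geq2$ we have
$$\cV_{\cW,\delta}(T)\ll_\delta T^a(\log T)^n.$$
\end{proposition}
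\begin{proof}
Write $Q_1=\Pi+Q_0$, where $\Pi$ is a polytope with rational vertices. By Lemma \ref{recession} there is $\kappa>0$ with $\ip{\alpha_\varphi}\tau\leq-\kappa\|\tau\|$ on $Q_0$. So the supremum of $\ip{\alpha_\varphi}\tau$ on $Q_1$ is attained at a vertex of $\Pi$, which proves the first assertion. Writing $Q_R=R\Pi+Q_0$, we also get a constant $C$ with
\begin{equation}\label{decay}
\ip{\alpha_\varphi}\tau\leq aR-\kappa\max(0,\|\tau\|-CR)\qquad(\tau\in Q_R).
\end{equation}

Let $R=\log T$, and suppose that $\bar\varphi(e^{-\tau})$ lies in the set defining $\cV_{\cW,\delta}(T)$. By Proposition \ref{chart}(4) and \eqref{degbound},
$$\deg_\tau(\varphi v)\leq R+O(1),\qquad\deg_\tau(\varphi w)\geq-O(1)\quad(w\in\cW).$$
Thus, for some choice of the $\ell_w$, the point $\tau$ satisfies the inequalities of $Q_R$ up to bounded errors. Hoffman's lemma \cite{Hof52} says that the distance from a point to a nonempty polyhedron is at most a constant times the largest violation of the defining inequalities, the constant depending only on their linear parts. So $\tau$ lies within bounded distance of $Q_R$, and \eqref{decay} holds for $\tau$ up to a bounded error. Integrating by Proposition \ref{chart}(2),(3), we obtain $\cV_{\cW,\delta}(T)\ll e^{aR}R^n$.
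\end{proof}

\section{Nondivergence}\label{nondiv}
Fix a chart $\varphi$ and a point $\tau\in\Omega_\varphi$ with $\ip{\alpha_\varphi}\tau=a$. Our goal in this section is Proposition \ref{nearlybounded}. It says that a definite proportion of the part of $G$ described by $\tau$ stays within distance $O(\eps\log T)$ of $\Ga$.

Let $r=\dim\bG$, and let $X_1,\dots,X_{r-n}$ be a rational basis of the Lie algebra of $\bH$. For $x=(z,y)\in(0,1)^n\times\bR^{r-n}$ put
$$g(x)=\varphi(z)\exp(y_1X_1+\dots+y_{r-n}X_{r-n}).$$
In every representation, the entries of $g(x)$ and $g(x)^{-1}$ belong to $\cR_r$. For $0<\eps<1$ we use the weights
$$\theta^0=(\tau,0)\in\bR^r_{\geq0},\qquad\theta=\theta^0+\eps\one.$$
The constants $C_1,C_2,\dots$ below do not depend on $\eps$ or $T$. Implied constants may depend on $\eps$.

First we pass from test vectors to arbitrary rational vectors.

\begin{lemma}\label{alldeg}
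There is $C_1>0$ such that $\deg_\theta(gw)\geq-C_1\eps$ for every nonzero $w\in W_2(\bQ)$.
\end{lemma}
\begin{proof}
Expand $\exp(\sum y_iX_i)w=\sum_\beta y^\beta w_\beta$. The vectors $w_\beta$ are rational, and
$$\deg_{\theta^0}(gw)=\max_\beta\deg_\tau(\varphi w_\beta).$$
A neighborhood of $1$ in $H$ is Zariski dense in the connected group $\bH$. Hence the span of the $w_\beta$ is the span of $\bH w$, and it is $\bH$-stable. Let $w_{\beta_1},\dots,w_{\beta_d}$ be a basis of this span, and let $u\in W_3$ be its wedge product. The group $\bH$ acts on $u$ through a $\bQ$-character, which must be trivial. So $u$ is a test vector. By the choice of $\cW_1$ and since $\tau\in\Omega_\varphi$,
$$0\leq\deg_\tau(\varphi u)\leq\sum_{i=1}^d\deg_\tau(\varphi w_{\beta_i})\leq d\deg_{\theta^0}(gw).$$
By Lemma \ref{finite}, only finitely many degree functions occur as $w$ varies. Each is Lipschitz, and the lemma follows.
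\end{proof}

Lemma \ref{alldeg} concerns one vector at a time. We need a bound for all integral vectors simultaneously, and here it matters that the charts have algebraic coefficients.

\begin{theorem}[Schmidt {\cite[Chapter VI]{Sch80}}]\label{subspace}
Let $d\geq2$, let $\ell_1,\dots,\ell_d$ be linearly independent linear forms on $\bR^d$ with real algebraic coefficients, and let $\eta>0$. The nonzero $w\in\bZ^d$ with $\prod_i|\ell_i(w)|<\|w\|^{-\eta}$ lie in finitely many proper rational subspaces.
\end{theorem}

For $w\in W_1$ write $g(x)w=\sum_mL_m(w)x^m$. The $L_m$ are linear maps defined over $\bK$. The sets $\{w\in W_1(\bK):\deg_\theta(gw)\leq c\}$ form a filtration by subspaces, so $\deg_\theta(gw)$ takes finitely many values for $w\neq0$. Let $c_*$ be the least of them, and put
$$\cM=\{m:\ L_m\neq0,\ -\ip m\theta\geq c_*\}.$$
This set is finite, because all coordinates of $\theta$ are positive. For $T\geq1$ and $w\in W_1(\bR)$ define
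$$|w|_T=\max_{m\in\cM}T^{-\ip m\theta}\|L_m(w)\|.$$

\begin{proposition}\label{supnorm}
For all sufficiently large $T$, every nonzero $w\in\bigwedge\bZ^k$ satisfies $|w|_T\geq T^{-(C_1+1)\eps}$.
\end{proposition}
\begin{proof}
We prove, by induction on $d$, that the assertion holds for the integral vectors of any given rational subspace $W'\subset W_1$ of dimension $d\geq1$.

Choose a basis $e_1,\dots,e_d$ of $W'(\bK)$ such that each member of the filtration meets $W'(\bK)$ in the span of some of the $e_i$. Put $c_i=\deg_\theta(ge_i)$, and let $\ell_1,\dots,\ell_d$ be the dual basis. The form $\ell_i$ vanishes on the vectors of $W'(\bK)$ of degree less than $c_i$. These vectors make up the common kernel in $W'(\bK)$ of the $L_m$ with $-\ip m\theta\geq c_i$. So $\ell_i$ is a linear combination of the coordinates of those $L_m$, and
\begin{equation}\label{forms}
|\ell_i(w)|\ll T^{-c_i}|w|_T\qquad(w\in W'(\bR),\ T\geq1).
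\end{equation}
The vector $e_1\wedge\dots\wedge e_d$ is proportional to a nonzero element of $W_2(\bQ)$. Lemma \ref{alldeg} therefore gives $\sum_ic_i\geq-C_1\eps$.

Suppose that $w\in W'$ is a nonzero integral vector with $|w|_T<T^{-(C_1+1)\eps}$. By \eqref{forms},
$$\prod_{i=1}^d|\ell_i(w)|\ll T^{C_1\eps-d(C_1+1)\eps}\leq T^{-\eps},\qquad\|w\|\ll T^{C}$$
for some $C\geq1$ independent of $w$ and $T$. If $d=1$, then $|\ell_1(w)|\gg1$, so $T$ is bounded. If $d\geq2$ and $T$ is large, then $w$ satisfies the inequality of Theorem \ref{subspace} with $\eta=\eps/2C$. So it lies in one of finitely many proper rational subspaces of $W'$, which do not depend on $T$. The induction hypothesis for these subspaces bounds $T$.
\end{proof}

We use the nondivergence theorem in the following form. It combines \cite[Theorem 5.2]{KM98} with the fact that polynomials of bounded degree are uniformly $(C,\alpha)$-good \cite[\S3]{BKM01}.

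\begin{theorem}[Kleinbock--Margulis]\label{KM}
Given $r$, $k$ and $J$, there are $C,\beta>0$ with the following property. Let $\cB\subset\bR^r$ be a ball, and let $\tilde\cB$ be the concentric ball of $3^k$ times the radius. Let $h:\tilde\cB\to\GL(k,\bR)$ be a polynomial map of degree at most $J$, and let $0<\rho\leq1/k$. Suppose that $\sup_{s\in\cB}\|h(s)w\|\geq\rho$ for all $1\leq j\leq k$ and all nonzero $w\in\bigwedge^j\bZ^k$. Then for $0<\eta\leq1$, the set of $s\in\cB$ for which $h(s)\bZ^k$ contains a nonzero vector of norm less than $\eta\rho$ has measure at most $C\eta^\beta\Vol(\cB)$.
\end{theorem}

Fix a ball $\cB$ with $\tilde\cB\subset[1,2]^r$. For $s\in[1,2]^r$ and large $T$, put
$$x_T(s)=(T^{-\theta_1}s_1,\dots,T^{-\theta_r}s_r)\in(0,1)^r,\qquad g_T(s)=g(x_T(s)).$$

\begin{proposition}\label{nearlybounded}
Let $C_2=C_1+2$ and $j_T=\lceil C_2\eps\log T\rceil$. For all sufficiently large $T$, the set
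$$\mathcal E_T=\{s\in\cB:g_T(s)\in B^{j_T}\Ga\}$$
has measure at least $\frac12\Vol(\cB)$.
\end{proposition}
\begin{proof}
We first replace $g$ by a Laurent polynomial. In the representation $V_0$ write $g(x)=\sum_mg_mx^m$. Choose $M$ such that all exponents occurring in $g$ and $g^{-1}$ are at least $-M\one$. Write $|m|=\sum_im_i$ and $|\theta|=\sum_i\theta_i$, and let
$$g^\flat(x)=\sum_{|m|\leq J_0}g_mx^m,$$
with $J_0$ to be chosen in terms of $\eps$. Every coordinate of $x=x_T(s)$ is at most $2T^{-\eps}$, so
$$\|g(x)-g^\flat(x)\|\ll T^{M|\theta|}(2T^{-\eps})^{J_0+Mr},\qquad\|g(x)^{-1}\|\ll T^{M|\theta|}.$$
Hence, if $J_0$ is large, then $g^\flat(x)g(x)^{-1}\to1$ as $T\to\infty$, uniformly in $s\in[1,2]^r$.

On $\bigwedge^jV_0$, the coefficients of $x^m$ in the actions of $g$ and $g^\flat$ agree whenever $|m|\leq J_0-kMr$. We take $J_0$ so large that this holds for all $m\in\cM$.

Now $h_T(s)=s^{M\one}g^\flat(x_T(s))$ is a polynomial in $s$ of degree at most $J_0+Mr$, and it is invertible on $[1,2]^r$ for large $T$. Let $w\in\bigwedge^j\bZ^k$ be nonzero. For $m\in\cM$, the coefficient of $s^{m+jM\one}$ in the polynomial $h_T(s)w$ is $T^{-\ip m\theta}L_m(w)$. All norms on a space of polynomials of bounded degree are equivalent. So Proposition \ref{supnorm} gives
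$$\sup_{s\in\cB}\|h_T(s)w\|\gg|w|_T\geq T^{-(C_1+1)\eps}.$$
Apply Theorem \ref{KM} with a constant $\eta$ for which $C\eta^\beta\leq\frac12$. For at least half of the points $s\in\cB$, all nonzero vectors of $h_T(s)\bZ^k$ have norm $\gg T^{-(C_1+1)\eps}$. The same then holds for $g_T(s)\bZ^k$. For large $T$ this lower bound exceeds $T^{-C_2\eps}$, and Lemma \ref{reduction} completes the proof.
\end{proof}

\section{Proofs of Theorem \ref{thA} and Theorem \ref{thB}}\label{proof}
\begin{proof}[Proof of Theorem \ref{thB}]
Let $\cW$ and $a$ be as in section \ref{con}. The two upper bounds are Lemma \ref{upper} and Proposition \ref{volume}. For the lower bound we keep the notation of section \ref{nondiv}.

Consider the map $s\mapsto g_T(s)\Ga_H$ from $\cB$ to $G/\Ga_H$. For large $T$ its fibers have bounded cardinality. Indeed, the image of a point in $G/H$ determines $z$ up to boundedly many choices, by Proposition \ref{chart}(2). Given $z$, the coordinate $y$ is determined, because $y\mapsto\exp(\sum y_iX_i)\Ga_H$ is injective near $0$.

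For small $y$, the pullback of $m_G$ by $g$ is comparable to the product of $\bar\varphi^*m_{G/H}$ and $dy$. By Proposition \ref{chart}(3), the pullback of $m_G$ by $g_T$ is therefore
$$\asymp T^{\ip{\alpha_\varphi}{\tau+\eps\one}-(r-n)\eps}\,ds.$$
Together with Proposition \ref{nearlybounded}, this shows that the image of $\mathcal E_T$ in $G/\Ga_H$ has measure $\gg T^{a-C_3\eps}$.

For $s\in\mathcal E_T$ write $g_T(s)=b\gamma$, with $b\in B^{j_T}$ and $\gamma\in\Ga$. Since $H$ fixes $v$ and $\deg_\tau(\varphi v)\le1$, Proposition \ref{chart}(4) gives $\|g_T(s)v\|\ll T^{1+C_4\eps}$. As $B$ is symmetric, \eqref{powers} yields
$$\|\gamma v\|\leq T^{1+C_5\eps}$$
for large $T$. So the image of $\mathcal E_T$ is covered by the sets $B^{j_T}\gamma\Ga_H/\Ga_H$, where $\gamma$ runs over the classes in $\Ga/\Ga_H$ satisfying this inequality. By \eqref{powers} again, each of these sets has measure $\ll T^{C_6\eps}$. Using \eqref{cosets}, we conclude that
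$$N(T^{1+C_5\eps})\gg T^{a-(C_3+C_6)\eps}$$
for all large $T$. The constants $C_i$ do not depend on $\eps$, and $\eps$ is arbitrary. This proves the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $\Ga^1=\Ga\cap G^1$, and let $N^1(T)$ be the counting function of $\Ga^1v$. The group $\Ga$ is a finite union of cosets $\gamma_i\Ga^1$, and each $\gamma_i$ changes norms by a bounded factor. Hence $N^1(T)\leq N(T)\leq CN^1(CT)$ for some $C$. Now apply Theorem \ref{thB} to $\bG^1$ and $\Ga^1$.
\end{proof}

\section{A variety with no asymptotic formula}\label{app}
This section is devoted to Theorem \ref{thC}, and is independent of the previous ones. Let $E=\bQ(\xi)$, and let $\xi=\xi_1,\dots,\xi_d$ be the conjugates of $\xi$. Choose a quaternion algebra $\mathcal D$ over $E$ which splits at the first real place and ramifies at the other $d-1$. Let $\cO$ be a maximal order of $\mathcal D$, and $\cO^1$ its group of elements of reduced norm one. We have
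$$\mathcal D\otimes_\bQ\bR=M(2,\bR)\times\mathbb H^{d-1},$$
and we write $l_1,\dots,l_d$ for the components of $l$. On $M(2,\bR)$ we use the norm $\|y\|^2=\operatorname{Tr}(y^ty)$, and on $\mathbb H$ the square root of the reduced norm. Direct sums carry the orthogonal sum of the norms.

The map $l\mapsto l_1$ embeds $\cO^1$ as a cocompact lattice in $\SL(2,\bR)$. By the classical hyperbolic lattice point theorem (see for instance \cite{EM93}), there is $\kappa>0$ with
\begin{equation}\label{fuchs}
\nu(Y):=\#\{l\in\cO^1:\|l_1\|\leq Y\}\sim\kappa Y^2.
\end{equation}

Let $\bG=\SL(2)\times\operatorname{Res}_{E/\bQ}\SL_1(\mathcal D)$. It acts on $M(2,\bQ)\oplus\mathcal D^2$ by
$$(m,l)\cdot(y,x)=(my,\,l\,mx),$$
where $x$ is a column vector and $l$ multiplies each entry on the left. We take the lattice $M(2,\bZ)\oplus\cO^2$, the vector $v=(I,(\xi,1)^t)$, and $\mathbf X=\bG v$.

From a point $(y,x)=(m,l)\cdot v$ one recovers $m$ as $y$, and $l$ as the second entry of $y^{-1}x$. So the orbit map is a closed embedding, and $\mathbf X(\bZ)$ is the orbit of $v$ under $\SL(2,\bZ)\times\cO^1$. Put $e_i=(\xi_i,1)^t$ and $e=e_1$. Since $\|l_i\|=1$ for $i\geq2$,
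$$\|(m,l)\cdot v\|^2=f(m)+\|me\|^2\|l_1\|^2,\qquad f(m):=\|m\|^2+\sum_{i\geq2}\|me_i\|^2\asymp\|m\|^2.$$
Consequently
\begin{equation}\label{count}
N_{\mathbf X}(T)=\sum_{f(m)\leq T^2}\nu\left(\frac{\sqrt{T^2-f(m)}}{\|me\|}\right).
\end{equation}
Here and below $m$ runs over $\SL(2,\bZ)$. Define
$$S(t)=\sum_{f(m)\leq t}\|me\|^{-2},\qquad F(t)=\int_0^tS(u)\,du=\sum_{f(m)\leq t}\frac{t-f(m)}{\|me\|^2}.$$

\begin{lemma}\label{cf}
There is $C>0$ such that for large $R$
$$S(R^2)\ll R\,q(2R),\qquad S(CR^2)\gg R\,q(R).$$
\end{lemma}
\begin{proof}
For a row vector $u=(u_1,u_2)$ put $\Delta(u)=|u_1\xi+u_2|$. The rows $u^{(j)}=(q_j,-p_j)$ satisfy $\Delta(u^{(j)})<1/q_{j+1}$, and two consecutive ones form a basis of $\bZ^2$.

For the upper bound, let $q_j=q(2R)$ and $\|m\|\leq R$. One row $u$ of $m$ is not proportional to $u^{(j)}$. Taking the determinant of these two vectors,
$$1\leq q_j\Delta(u)+|u_1|\Delta(u^{(j)})\leq q_j\Delta(u)+\tfrac12.$$
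Hence $\|me\|\geq1/(2q_j)$.

Next we claim that the number of $m$ with $\|m\|\leq R$ and $\|me\|\leq\rho$ is $O(R\rho)$. Both rows of such an $m$ lie in the parallelogram $|u_1|\leq R$, $\Delta(u)\leq\rho$, of area $4R\rho$. If this parallelogram contains a basis of $\bZ^2$, then it contains $O(R\rho)$ lattice points, by Pick's formula. The bases it contains correspond, up to signs and order, to edges of the Farey graph between its primitive points. That graph is planar, so there are $O(R\rho)$ such edges, which proves the claim. Summing $R\rho\cdot\rho^{-2}$ over dyadic $\rho\geq1/(2q_j)$ gives $S(R^2)\ll Rq_j$.

For the lower bound, let $q_j=q(R)$. For each integer $0\leq i\leq R/q_j$, take the matrix with rows $u^{(j)}$ and $\pm(u^{(j-1)}+iu^{(j)})$, the sign being chosen to make the determinant one. Its norm is $O(R)$. Since $i<q_{j+1}/q_j$, both rows have $\Delta\leq2/q_j$. These matrices contribute $\gg(R/q_j)q_j^2$ to $S(CR^2)$.
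\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
As $S$ is nondecreasing, $\frac t2S(t/2)\leq F(t)\leq tS(t)$. By Lemma \ref{cf}, for some $c_0>0$
\begin{equation}\label{Fbounds}
T^3q(c_0T)\ll F(T^2)\ll T^3q(2T).
\end{equation}
By \eqref{fuchs}, for every $\eta>0$ we have $|\nu(Y)-\kappa Y^2|\leq\eta Y^2+O_\eta(1)$ for all $Y\geq0$. The sum \eqref{count} has $O(T^2)$ terms, while $F(T^2)\gg T^3$. It follows that
$$N_{\mathbf X}(T)\sim\kappa F(T^2).$$
With \eqref{Fbounds}, this proves the two-sided estimate of the theorem. In particular $N_{\mathbf X}(T)\ll T^4$ always, and $N_{\mathbf X}(T)\gg T^4$ along the sequence $T=q_j/c_0$.

We prove (1). If $N_{\mathbf X}(T)\sim cT^a(\log T)^b$, the last sentence forces $a=4$ and $b=0$. So $F(t)\sim c't^2$ for some $c'>0$. Since $S$ is monotone, this implies $S(t)\sim2c't$, and hence the jump of $S$ at $t$ is $o(t)$. But the matrix $m_j$ with rows $u^{(j)}$ and $\pm u^{(j-1)}$ has $f(m_j)\asymp q_j^2$ and $\|m_je\|^{-2}\gg q_j^2$. So the jump of $S$ at $t=f(m_j)$ is $\gg t$, a contradiction.

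For (2) and (3), we use two consequences of the two-sided estimate. At $T=q_{j+1}/3$ it gives $N_{\mathbf X}(T)\ll T^4q_j/q_{j+1}$. For $q_j\leq c_0T<q_{j+1}$ it gives $N_{\mathbf X}(T)\gg T^4q_j/q_{j+1}$. The upper limit of $\log N_{\mathbf X}(T)/\log T$ is $4$. Hence the limit exists if and only if $\log q_{j+1}/\log q_j\to1$. In the same way, $N_{\mathbf X}(T)\gg T^4(\log T)^{-b}$ holds if and only if $q_{j+1}\ll q_j(\log q_j)^b$.
\end{proof}

\end{document}
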